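# The optimal constant in Escobar's Steklov inequality tends to 3/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta_n$ be the infimum of the first nonzero Steklov eigenvalue over compact $n$-manifolds with nonnegative Ricci curvature and boundary principal curvatures at least $1$. Escobar proved $\beta_n\ge 1/2$ and conjectured $\beta_n=1$. After the conjecture was disproved, Girouard and Hélière asked whether $\beta_n=1/2$. We prove that $\beta_n>1/2$ in every dimension and that $\beta_n\to 3/4$. In each dimension $n\ge3$ we also find the sharp constant when the ratio of boundary area to volume tends to infinity. It equals $(3n-2)/(4n-4)$ and is approached by metrics on the ball.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian manifold with nonempty boundary and outward normal $\nu$. Write $\mathrm{II}(X,Y)=\langle\nabla_X\nu,Y\rangle$ and $H=\operatorname{tr}\mathrm{II}$. The first nonzero Steklov eigenvalue is
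$$\sigma_1(M)=\inf\left\{\int_M|\nabla u|^2:\ \int_{\partial M}u=0,\ \int_{\partial M}u^2=1\right\}.$$

Escobar [E1] sought geometric lower bounds for $\sigma_1$ in two directions. The first uses isoperimetric constants and led to Jammes's Cheeger inequality $\sigma_1\ge hh'/4$ [J]. The second asks for a Steklov version of Lichnerowicz's theorem, with a bound depending on curvature alone. Let $\mathcal M_n$ be the class of $n$-manifolds with $\mathrm{Ric}\ge0$ and $\mathrm{II}\ge1$, and put
$$\beta_n=\inf_{M\in\mathcal M_n}\sigma_1(M).$$

### Previous results

* Escobar [E1] proved $\beta_2=1$ and $\beta_n\ge1/2$. In [E2] he conjectured $\beta_n=1$.
* Xia and Xiong [XX] proved $\sigma_1\ge1$ when the sectional curvature is nonnegative.
* Duncan and Kumar [DK], and Liu and Yang [LY], improved the bound $1/2$ by amounts that depend on further geometric data. These estimates do not raise the lower bound for $\beta_n$.
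* In 2026 the conjecture was disproved by small perturbations of the Euclidean ball. Girouard and Hélière [GH] treated $n=3$. Sun, Wang and Wang [SWW] treated $n\ge100$, and every $n\ge3$ in the version cited in [GH].

The known bounds were therefore $1/2\le\beta_n<1$. Girouard and Hélière pose the problem of determining $\beta_n$, also for metrics on the ball, and ask whether $\beta_n=1/2$ in every dimension.

### New results

Put
$$c_n=\frac{3n-2}{4(n-1)}=\frac34+\frac1{4(n-1)},\qquad c_\infty=\frac34 .$$

**Theorem 1.** *We have*
$$\lim_{n\to\infty}\beta_n=\frac34 .$$
*Moreover, there is a universal constant $c>0$ such that $\frac12+c\le\beta_n\le c_n$ for every $n\ge3$. Both statements also hold for the infimum over metrics on the ball.*

For example, $\beta_3\le7/8$. The theorem rests on the following two matching results.

**Theorem 2.** *Let $M_i\in\mathcal M_{n_i}$ with $n_i\to n\in\{3,4,\dots,\infty\}$. Suppose that $|\partial M_i|/|M_i|\to\infty$, which is automatic if $n=\infty$. Then*
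$$\liminf_{i\to\infty}\sigma_1(M_i)\ge c_n .$$

**Theorem 3.** *For every finite $n\ge3$ there are smooth metrics on the closed $n$-ball with $\mathrm{Ric}>0$, $\mathrm{II}\ge1$, $|\partial M|/|M|\to\infty$ and $\sigma_1\to c_n$.*

Since $c_2=1=\beta_2$, it is natural to conjecture that $\beta_n=c_n$ for every $n$. We do not prove this. By Theorem 2, it can fail only if minimizing sequences have bounded $|\partial M|/|M|$. Our lower bounds are proved by contradiction and give neither a value for $c$ nor a rate of convergence.

### The method

Escobar applies Reilly's formula to the eigenfunction $u$. We apply it to an auxiliary function. When $|\partial M|/|M|$ is large, we show that boundary measure acts on slowly varying functions like $\rho$ times volume measure, for a density $0<\rho<\infty$. Formally, the auxiliary function solves
$$\Delta w=-\tfrac n{n-1}\,\rho^{1/2}u,\qquad \partial_\nu w=\rho^{-1/2}u .$$
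The density $\rho$ exists only in a limit, so we replace its powers by averages of solutions of Robin problems. Sections 2–5 carry this out with estimates independent of the dimension. Section 6 constructs the examples.

## 2. Normalization and Robin problems

Given $M\in\mathcal M_n$, let $\delta=|M|/|\partial M|$ and multiply the metric by $\delta^{-2}$. This multiplies $\sigma_1$ by $\delta$, and the new metric satisfies
$$\mathrm{Ric}\ge0,\qquad \mathrm{II}\ge\delta>0,\qquad |\partial M|=|M| .$$
We call such a pair $(M,\delta)$ *normalized*. All manifolds in Sections 2–5 are normalized.

Let $m$ and $\mu$ be the volume and boundary measures divided by $|M|$. Both are probability measures. Write $\|\cdot\|$ for the $L^2(m)$ norm, $E(\varphi)=\|\nabla\varphi\|^2$, and $\nabla^T$ for the tangential gradient on $\partial M$.

Reilly's formula [R] states that, for smooth $w$,
$$\int\big((\Delta w)^2-|\nabla^2w|^2-\mathrm{Ric}(\nabla w,\nabla w)\big)dm=\int\big(Hw_\nu^2+\mathrm{II}(\nabla^Tw,\nabla^Tw)-2\langle\nabla^Tw_\nu,\nabla w\rangle\big)d\mu .$$
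Taking $\Delta w=1$ and $w_\nu=1$ gives $1-1/n\ge(n-1)\delta$, that is,
$$\delta\le 1/n. \tag{1}$$
This proves the assertion about $n=\infty$ in Theorem 2. Since $H\ge\delta$, Reilly's formula also gives
$$\|\nabla^2w\|^2+\delta\int|\nabla w|^2d\mu\le\|\Delta w\|^2+2\int\langle\nabla^Tw_\nu,\nabla w\rangle\,d\mu . \tag{2}$$

For $t,\varepsilon>0$, let $z=z_{t,\varepsilon}$ minimize
$$\varepsilon E(z)+t\int(1-z)^2dm+\int z^2d\mu . \tag{3}$$
It is smooth and solves $\varepsilon\Delta z=-t(1-z)$ with $\varepsilon z_\nu=-z$. By the maximum principle, $0<z<1$. For Lipschitz $\varphi$,
$$\varepsilon\int\langle\nabla z,\nabla\varphi\rangle\,dm=t\int(1-z)\varphi\,dm-\int z\varphi\,d\mu . \tag{4}$$
Define the energy density and the stress tensor by
$$e=e_{t,\varepsilon}=\varepsilon|\nabla z|^2,\qquad S=2\varepsilon\,dz\otimes dz-e\,g .$$

**Lemma 4.** *The following estimates hold.*

(a) $\displaystyle\sum_{k\ge1}\int e_{t,2^k}\,dm\le2$.

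(b) *If $\varepsilon'\le\varepsilon$, then* $\displaystyle\int e_{t,\varepsilon}\,e_{t,\varepsilon'}\,dm\le2t\int e_{t,\varepsilon}\,dm+4t^2\varepsilon'/\varepsilon$.

(c) *For Lipschitz $h$,* $\displaystyle\int eh^2dm\le2\int h^2d\mu+4\varepsilon E(h)$.

(d) *For every smooth vector field $Y$ with $\langle Y,\nu\rangle\ge0$,*
$$\int\langle\nabla^T(z^2),Y\rangle\,d\mu+\int\langle\nabla(t(1-z)^2),Y\rangle\,dm\le-\int\langle S,\nabla Y\rangle\,dm+\frac1\varepsilon\int\langle Y,\nu\rangle\,d\mu .$$

*Proof.* (a) Let $\mathcal J(\varepsilon)\in[0,1]$ be the minimum of (3). Using $z_{t,\varepsilon}$ as a competitor gives $\mathcal J(\varepsilon/2)\le\mathcal J(\varepsilon)-\frac12\int e_{t,\varepsilon}\,dm$. The sum telescopes.

(b) Write $z',e'$ for the functions with parameter $\varepsilon'$, and put $I=\int ee'\,dm$. For $w=z$ the last term of (2) is nonpositive, so $\|\nabla^2z\|\le\|\Delta z\|\le t/\varepsilon$. Apply (4) to $z'$ with $\varphi=z'e$. This gives
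$$I\le t\int e\,dm+2\varepsilon\varepsilon'\int|\nabla z'||\nabla z||\nabla^2z|\,dm\le t\int e\,dm+2t\sqrt{\varepsilon'/\varepsilon}\,\sqrt I .$$
The last term is at most $I/2+2t^2\varepsilon'/\varepsilon$.

(c) Taking $\varphi=(z-1)h^2$ in (4) gives
$$\int eh^2dm\le\int h^2d\mu+2\Big(\int eh^2dm\Big)^{1/2}\big(\varepsilon E(h)\big)^{1/2}.$$
Now absorb the last term as in (b).

(d) This is a Rellich–Pohozaev identity. In $M$ we have $\operatorname{div}S=2\varepsilon\Delta z\,dz=d\big(t(1-z)^2\big)$. On $\partial M$,
$$S(\nu,Y)=-\langle\nabla^T(z^2),Y\rangle+\big(z^2/\varepsilon-\varepsilon|\nabla^Tz|^2\big)\langle Y,\nu\rangle .$$
Apply the divergence theorem to $S(\cdot,Y)$. ∎

## 3. A limiting Reilly inequality

### The limiting density

Let $(M_i,\delta_i)$ be normalized, with $n_i\to n\le\infty$. Put $\lambda_i=n_i/(n_i-1)$ and $\lambda=\lim\lambda_i$. Note that $c_n=(\lambda+2)/4$.

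Suppose we are given positive numbers $\theta_i\to0$ and finitely many uniformly bounded sequences of Lipschitz functions $\eta_i$ on $M_i$ with $E(\eta_i)\le\theta_i$. We call these sequences *observables*.

There are numbers $\varepsilon_i$ such that
$$\varepsilon_i\to\infty,\qquad\varepsilon_i\theta_i\to0,\qquad\int e_{t,2^j\varepsilon_i}\,dm_i\to0\quad\text{for all }t\in\mathbb Q_{>0},\ j\ge1. \tag{5}$$
To see this, enumerate $\mathbb Q_{>0}$ as $(t_l)_{l\ge1}$ and set
$$G_i(k)=\sum_{l,j\ge1}2^{-l-j}\int e_{t_l,2^{k+j}}\,dm_i .$$
By Lemma 4(a), $\sum_{k\ge0} G_i(k)\le2$. Choose integers $K_i\to\infty$ with $4^{K_i}\theta_i\to0$. Then choose $k_i\in[K_i,2K_i]$ with $G_i(k_i)\le2/K_i$, and put $\varepsilon_i=2^{k_i}$.

The observables and the functions $z_{t,2^j\varepsilon_i}$ together map $M_i$ into a fixed countable product $\Omega$ of compact intervals. After passing to a subsequence, the images of $m_i$ and $\mu_i$ converge weakly to probability measures $m_\infty$ and $\mu_\infty$ on $\Omega$. We denote the coordinate functions on $\Omega$ by $\eta$ and $z_{t,j}$.

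Let $\varphi$ be a polynomial in the coordinates, pulled back to $M_i$. By (5), $\varepsilon_iE(\varphi)\to0$. Hence the left side of (4), with $\varepsilon=2^j\varepsilon_i$, tends to zero. Polynomials are dense in $C(\Omega)$, so
$$z_{t,j}\,\mu_\infty=t(1-z_{t,j})\,m_\infty . \tag{6}$$
Let $\rho:\Omega\to[0,\infty]$ be the ratio of the densities of $\mu_\infty$ and $m_\infty$ with respect to $m_\infty+\mu_\infty$. Then (6) says that, almost everywhere for both measures,
$$z_{t,j}=Z_t:=\frac t{t+\rho}\qquad\text{for every }j. \tag{7}$$

### The inequality

Fix finitely many numbers $a_k>0$ and $t_k\in\mathbb Q_{>0}$. For constants $\alpha_0,\gamma_0$, define on $\Omega$
$$\alpha=\alpha_0+\sum_ka_kZ_{t_k}^2,\qquad\gamma=\gamma_0+\sum_ka_kt_k(1-Z_{t_k})^2,\qquad q=\sum_ka_kZ_{t_k}. \tag{8}$$

**Proposition 5.**

(A) *Let $\alpha_0\ge0$, and choose $\gamma_0$ so that $\lambda\int\gamma\,dm_\infty+\int\alpha\,d\mu_\infty=0$. Then*
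$$\lambda\int\gamma^2dm_\infty+2\int\alpha\gamma\,d\mu_\infty\le0 .$$

(B) *Let $\alpha_0=\gamma_0=0$ and suppose $\delta_i\le\theta_i$. Let $U_i$ be smooth functions with*
$$|U_i|\le C,\qquad|\nabla U_i|\le C\sqrt{\delta_i},\qquad\|\nabla^2U_i\|\le C\delta_i . \tag{9}$$
*Suppose $U_i$ and $p_i=|\nabla U_i|/\sqrt{\delta_i}$ are among the observables. Then for some constant $b\in[-C,C]$,*
$$\lambda\int\gamma^2(U-b)^2dm_\infty+2\int\alpha\gamma\,(U-b)^2d\mu_\infty\le\int q^2p^2d\mu_\infty .$$

*Proof.* We treat both cases together, taking $U_i=1$ and $p_i=0$ in case (A).

Fix an integer $J\ge1$. We work on $M_i$ and mostly omit the index $i$. Constants $C$ are independent of $i$ and $J$. The symbol $o(1)$ refers to $i\to\infty$ with $J$ fixed.

**Step 1: averaging over scales.** Write $z_{kj}$ and $e_{kj}$ for the functions with parameters $(t_k,2^j\varepsilon_i)$. On $M_i$ define
$$\alpha=\alpha_0+\sum_{k,j}\frac{a_k}Jz_{kj}^2,\qquad\gamma=\gamma_{0,i}+\sum_{k,j}\frac{a_k}Jt_k(1-z_{kj})^2,$$
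$$q=\sum_{k,j}\frac{a_k}Jz_{kj},\qquad\bar e=\sum_{k,j}\frac{a_k}Je_{kj},$$
where $1\le j\le J$. By (5), Lemma 4(b), and the bound $\sum_{j,j'\le J}2^{-|j-j'|}\le3J$,
$$\int\bar e\,dm=o(1),\qquad\|\bar e\|^2\le C/J+o(1). \tag{10}$$

We arrange that
$$\lambda_i\int\gamma U\,dm+\int\alpha U\,d\mu=0. \tag{11}$$
In case (A) this determines the constant $\gamma_{0,i}$, which converges to $\gamma_0$. In case (B) we put $\gamma_{0,i}=0$ and replace $U_i$ by $U_i-b_i$. The constant $b_i$ is a weighted mean of $U_i$, since $\alpha,\gamma>0$.

**Step 2: the auxiliary function.** By (11) there is a smooth solution of
$$\Delta w=-\lambda_i\gamma U,\qquad w_\nu=\alpha U .$$
In particular $|\Delta w|\le C$. Let $B$ be the trace-free part of $\nabla^2w$, and put
$$X=\nabla w,\qquad h=\sqrt\delta\,|X|,\qquad N=\|B\|,\qquad W^2=\int h^2d\mu .$$
Since $|\nabla^2w|^2=|B|^2+(\Delta w)^2/n_i$, inequality (2) gives
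$$N^2+W^2\le\lambda_i\int\gamma^2U^2dm+2\int\alpha ph\,d\mu+2\int U\langle\nabla^T\alpha,X\rangle\,d\mu . \tag{12}$$

The field $Y=UX$ satisfies $0\le\langle Y,\nu\rangle=\alpha U^2\le C$. For each pair $(k,j)$, the corresponding stress tensor satisfies
$$\langle S,\nabla Y\rangle=U\Big(2\varepsilon B(\nabla z,\nabla z)+\big(\tfrac2{n_i}-1\big)e\,\Delta w\Big)+S(\nabla U,X).$$
Hence $|\langle S,\nabla Y\rangle|\le Ce\,(|B|+1+ph)$. Summing Lemma 4(d) with weights $a_k/J$ gives
$$\int U\langle\nabla^T\alpha,X\rangle\,d\mu\le-\int U\langle\nabla\gamma,X\rangle\,dm+R,$$
where
$$R=C\|\bar e\|N+C\int\bar e\,ph\,dm+o(1).$$
Testing the equation for $w$ against $\gamma U$ gives
$$-\int U\langle\nabla\gamma,X\rangle\,dm=\int\gamma\langle\nabla U,X\rangle\,dm-\lambda_i\int\gamma^2U^2dm-\int\alpha\gamma U^2d\mu .$$
Put $\mathcal A=\lambda_i\int\gamma^2U^2dm+2\int\alpha\gamma U^2d\mu$. Substituting into (12), we obtain
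$$N^2+W^2+\mathcal A\le2\int\alpha ph\,d\mu+2\int\gamma ph\,dm+2R . \tag{13}$$

**Step 3: the terms containing $p$.** These vanish in case (A). In case (B), fix $(k,j)$ and write $z=z_{kj}$, $e=e_{kj}$, $t=t_k$ and $\varepsilon=2^j\varepsilon_i$.

Kato's inequality gives $E(p)\le C\delta$ and $E(h)\le C\delta(N^2+1)$. Also $\varepsilon\delta=o(1)$ by (5). Lemma 4(c) therefore gives
$$\int eh^2dm\le2W^2+o(1)(N^2+1).$$
Since $p\le C$ and $\int e\,dm=o(1)$, the Cauchy–Schwarz inequality yields
$$\int eph\,dm\le o(1)(1+N+W)$$
and
$$\begin{aligned}\varepsilon\int|\nabla z||\nabla(ph)|\,dm&\le\big(\varepsilon E(p)\big)^{1/2}\Big(\int eh^2dm\Big)^{1/2}+C\Big(\int e\,dm\Big)^{1/2}\big(\varepsilon E(h)\big)^{1/2}\\&\le o(1)(1+N+W).\end{aligned}$$
Now take $\varphi=(1-z)ph$ in (4). We get
$$\int z^2ph\,d\mu+t\int(1-z)^2ph\,dm\le\int zph\,d\mu+o(1)(1+N+W).$$

**Step 4: conclusion.** Sum the last estimate with weights $a_k/J$ and insert it in (13). In both cases,
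$$N^2+W^2+\mathcal A\le2W\Big(\int q^2p^2d\mu\Big)^{1/2}+C\|\bar e\|N+o(1)(1+N+W).$$
Completing the squares in $N$ and $W$ and using (10), we find
$$\mathcal A\le\int q^2p^2d\mu+C/J+o(1).$$
Let $i\to\infty$, along a subsequence on which $b_i$ converges in case (B). All the integrands are continuous functions of the coordinates of $\Omega$. By (7), the limiting weights are those in (8), whatever the value of $J$. Finally let $J\to\infty$, taking a limit point of the constants $b$. ∎

## 4. Consequences

**Proposition 6.** *We have $0<\rho<\infty$ almost everywhere for both $m_\infty$ and $\mu_\infty$. Consequently, on any sequence of normalized manifolds, Lipschitz functions with $0\le\eta_i\le C$ and $E(\eta_i)\to0$ satisfy*
$$\int\eta_i\,dm_i\to0\quad\Longleftrightarrow\quad\int\eta_i\,d\mu_i\to0 . \tag{14}$$

*Proof.* Apply Proposition 5(A) with $\alpha=1+Z_t^2$ and $\gamma=\gamma_0+t(1-Z_t)^2$. By (6), $t\int(1-Z_t)\,dm_\infty\le1$, so $-3\le\gamma_0\le0$. Since $\int\alpha\gamma\,d\mu_\infty\le0$ and $1\le\alpha\le2$,
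$$t\,\mu_\infty(\rho=\infty)\le t\int(1-Z_t)^2d\mu_\infty\le6 .$$
Letting $t\to\infty$ shows that $\rho<\infty$ almost everywhere. Thus $\mu_\infty=\rho\,m_\infty$.

Next take $\alpha=Z_t^2/t$ and $\gamma=\gamma_0+(1-Z_t)^2$, and let $t\to0$. By (6),
$$\int\alpha\,d\mu_\infty=\int Z_t(1-Z_t)\,dm_\infty\to0 .$$
Hence $\gamma$ converges boundedly to $\mathbf 1_{\{\rho>0\}}-m_\infty(\rho>0)$. By Proposition 5(A), this limit vanishes $m_\infty$-almost everywhere. So $m_\infty(\rho>0)\in\{0,1\}$, and the value $0$ is excluded by $\int\rho\,dm_\infty=1$.

If (14) failed, we could pass to a subsequence on which one integral tends to zero and the other to a positive limit. Using $\eta_i$ as an observable would contradict the equivalence of $m_\infty$ and $\mu_\infty$. ∎

**Proposition 7.** *Suppose $\delta_i\to0$, $n_i\to n$, and $U_i$ satisfies (9). Then*
$$c_n\liminf_i\operatorname{Var}_{\mu_i}(U_i)\le\limsup_i\frac{E(U_i)}{\delta_i}.$$

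*Proof.* Use $U_i$ and $p_i$ as observables, with $\theta_i$ a large constant multiple of $\delta_i$. For the measure $da(t)=\frac2\pi t^{-3/2}dt$ on $(0,\infty)$ and for $0<\rho<\infty$,
$$\int Z_t^2\,da=\rho^{-1/2},\qquad\int t(1-Z_t)^2da=\rho^{1/2},\qquad\int Z_t\,da=2\rho^{-1/2}.$$
For a positive integer $r$, apply Proposition 5(B) with
$$t_k=(1+1/r)^k,\qquad a_k=a\big([t_k,t_{k+1}]\big),\qquad|k|\le r^2 .$$
Since $Z_t$ increases with $t$, we have $q\le2\rho^{-1/2}$. As $r\to\infty$, the Riemann sums $\alpha$ and $\gamma$ converge pointwise to $\rho^{-1/2}$ and $\rho^{1/2}$. Fatou's lemma and $\mu_\infty=\rho\,m_\infty$ give, for some $b$,
$$(\lambda+2)\int(U-b)^2d\mu_\infty\le4\int p^2dm_\infty .$$
Since $(\lambda+2)/4=c_n$ and $\int p_i^2\,dm_i=E(U_i)/\delta_i$, the claim follows. ∎

To apply this to eigenfunctions, we use the Neumann heat semigroup $P_\tau$. The spectral theorem gives
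$$\|\Delta P_\tau\varphi\|\le\|\varphi\|/\tau,\qquad E(P_\tau\varphi)\le E(\varphi),\qquad\|P_\tau\varphi-\varphi\|^2\le\tau E(\varphi). \tag{15}$$
Since $\mathrm{Ric}\ge0$ and $\mathrm{II}\ge0$, the maximum principle applied to $(P_\tau\varphi)^2+2\tau|\nabla P_\tau\varphi|^2$ gives the standard estimate
$$|\nabla P_\tau\varphi|\le\|\varphi\|_\infty/\sqrt{2\tau}. \tag{16}$$

We also need a theorem of Bayle and Rosales [BR]: on a compact convex domain with smooth boundary and $\mathrm{Ric}\ge0$, the relative isoperimetric profile
$$I(v)=\inf\{\operatorname{Per}_m(A):m(A)=v\}$$
is concave. Here $\operatorname{Per}_m$ is interior perimeter divided by $|M|$. A manifold with strictly convex boundary becomes such a domain when one attaches an expanding collar.

**Lemma 8.** *There is a universal $c>0$ such that the first nonzero Neumann eigenvalue $\Lambda$ of every normalized manifold satisfies $\Lambda\ge c\,\delta$.*

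*Proof.* The first part of the argument follows Ledoux [L] and E. Milman [M]. Passing to the orientation cover does not increase $\Lambda$, so we may assume $M$ is oriented.

By concavity, the Cheeger constant is $2I(1/2)$. Cheeger's inequality [C] then reads $\Lambda\ge I(1/2)^2$. So there is a set $A$ with $m(A)=1/2$ and $\operatorname{Per}_m(A)\le\sqrt\Lambda$. For $|\psi|\le1$, (16) gives
$$\int\psi\,(\mathbf 1_A-P_\tau\mathbf 1_A)\,dm=-\int_0^\tau\!\!\int_A\Delta P_s\psi\,dm\,ds\le\sqrt{2\tau}\,\operatorname{Per}_m(A).$$
Take $\tau=1/(32\Lambda)$ and $\varphi=P_\tau\mathbf 1_A$. Then $\int|\varphi-\mathbf 1_A|\,dm\le1/4$, so $\|\varphi-\frac12\|\ge1/4$ and $E(\varphi)\ge\Lambda/16$.

Put $\eta=|\nabla\varphi|/(4\sqrt\Lambda)$. By (16), (2) and (15),
$$0\le\eta\le1,\qquad\int\eta^2dm\ge\frac1{256},\qquad E(\eta)+\delta\int\eta^2d\mu\le64\Lambda .$$
Since $\delta\le1$, a sequence with $\Lambda_i/\delta_i\to0$ would contradict (14). ∎

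## 5. The lower bounds

Let $M\in\mathcal M_n$ have first Steklov eigenvalue $s\le9/10$. After normalization, the eigenvalue is $\sigma=s\delta$. Let $u$ be an eigenfunction with $\int u\,d\mu=0$ and $\int u^2d\mu=1$. Put
$$D=\int|\nabla u|^2d\mu,\qquad F=|\nabla u|/\sqrt D .$$
Since $\int|\nabla^Tu|^2d\mu=D-\sigma^2$, inequality (2) gives
$$\|\nabla^2u\|^2+2\sigma^3\le(2s-1)\,\delta D . \tag{17}$$
This is Escobar's proof that $s>1/2$. It also shows that
$$E(F)\le(2s-1)\delta,\qquad\text{while}\qquad\int F^2d\mu=1,\quad\int F^2dm=\sigma/D . \tag{18}$$

By the definition of $\sigma$, we have $\operatorname{Var}_\mu(F)\le E(F)/\sigma\le2-1/s\le8/9$. Thus $\int F\,d\mu\ge1/3$. If $x=\int\min(F,1)\,d\mu$, then
$$\int F\,d\mu\le x+\mu(F>1)^{1/2}\le2\sqrt x .$$
Therefore
$$\int\min(F,1)\,d\mu\ge1/36 . \tag{19}$$

### Proof of Theorem 2

Suppose that, along a subsequence, $\delta_i\to0$ and $s_i\to s<c_n$. Since $c_n\le7/8$, the estimates above apply. Write $T_L(x)=\max(-L,\min(x,L))$. The eigenvalue equation gives
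$$E(T_L(u))=\sigma\int u\,T_L(u)\,d\mu . \tag{20}$$

**Step 1: $\liminf\int|u_i|\,d\mu_i>0$.** By (18) and Lemma 8, $\operatorname{Var}_{m_i}(F_i)$ is bounded. If $\int F_i\,dm_i\to\infty$ along a subsequence, then $\int(1+F_i)^{-1}dm_i\to0$. But $\int(1+F_i)^{-1}d\mu_i\ge1/2$ by Jensen's inequality, contradicting (14). Hence $\sigma_i/D_i=\int F_i^2dm_i$ is bounded.

Suppose now that $\int|u_i|\,d\mu_i\to0$ along a subsequence. Applying (14) to $\min(|u_i|,1)$ gives $m_i(|u_i|\ge1)\to0$. By (20),
$$\int_{\{|u_i|<1\}}F_i^2\,dm_i\le\frac{\sigma_i}{D_i}\int|u_i|\,d\mu_i\to0 .$$
Thus $\int\min(F_i,1)\,dm_i\to0$, which contradicts (14) and (19).

**Step 2: truncation.** Pass to a subsequence on which the law of $u_i$ under $\mu_i$ converges to a probability measure $\pi$ on $\mathbb R$. The second moments are bounded, so integrals of continuous functions of linear growth converge. Together with Step 1, this gives
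$$\int x\,d\pi=0,\qquad0<v:=\int x^2d\pi\le1 .$$
Fix $L$ and put $\bar u_i=T_L(u_i)$. Using (20),
$$\operatorname{Var}_{\mu_i}(\bar u_i)\to\operatorname{Var}_\pi(T_L),\qquad\frac{E(\bar u_i)}{\delta_i}\to s\int x\,T_L(x)\,d\pi\le sv .$$

**Step 3: smoothing.** For $r>0$ put $U_{i,r}=P_{r/\delta_i}\bar u_i$. By (16), (2) and (15),
$$|U_{i,r}|\le L,\qquad|\nabla U_{i,r}|\le L\sqrt{\delta_i/(2r)},\qquad\|\nabla^2U_{i,r}\|\le\|\Delta U_{i,r}\|\le L\delta_i/r .$$
So Proposition 7 applies for each fixed $r$. Since $E(U_{i,r})\le E(\bar u_i)$, it gives
$$c_n\liminf_i\operatorname{Var}_{\mu_i}(U_{i,r})\le sv . \tag{21}$$

The functions $\eta_{i,r}=|U_{i,r}-\bar u_i|$ satisfy $\eta_{i,r}\le2L$, $E(\eta_{i,r})\le4\delta_i$ and $\|\eta_{i,r}\|^2\le r$. Applying (14) along arbitrary sequences $r_k\to0$, $i_k\to\infty$ shows that
$$\lim_{r\to0}\limsup_i\int\eta_{i,r}^2\,d\mu_i=0 .$$
Hence (21) implies $c_n\operatorname{Var}_\pi(T_L)\le sv$. Letting $L\to\infty$ gives $c_nv\le sv$, a contradiction. ∎

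### Proof that $\inf_{n\ge3}\beta_n>1/2$

Otherwise there is a sequence with $s_i\to1/2$, and we may assume $n_i\to n\le\infty$. By Theorem 2, $\delta_i$ stays bounded away from zero. Then (17) forces $D_i\to\infty$. By (18), $E(F_i)\to0$ and $\int F_i^2dm_i\to0$. This contradicts (14) and (19). ∎

## 6. Extremal metrics on the ball

We now prove Theorem 3. The notation of this section is independent of Sections 2–5. Fix $n\ge3$. The construction has three small parameters, chosen in the order $\eta$, $\zeta$, $\varepsilon$.

### The profile

For $|\vartheta|<\pi/2$ put
$$y=\sqrt{2(n-1)}\int_0^\vartheta\cos^{n/2}\phi\,d\phi,\qquad a=\cos\vartheta,\qquad u=\sin\vartheta .$$
Primes denote derivatives in $y$. We have
$$a'^2=\frac{a^{-n}-a^{2-n}}{2(n-1)},\qquad u'^2=\frac{a^{2-n}}{2(n-1)},\qquad Q:=-(n-1)aa''=\frac{na^{-n}-(n-2)a^{2-n}}4 .$$
For $\ell_0=a^{n-1}$ these formulas give $(a^2\ell_0')'=\frac n4a^{-1}-\frac{n+2}4a$. Hence
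$$Q\ell_0-(a^2\ell_0')'=a . \tag{22}$$

The variable $x=\int_0^ya^{-2n}dy$ ranges over all of $\mathbb R$. For $0<\eta<1$ let $\chi=\eta\cosh2x$. On the compact interval $I=\{y:\chi\le1\}$ put
$$\theta=\sqrt{1-\chi},\qquad\ell=\ell_0\theta .$$
The function $\ell^2$ is smooth and has simple zeros at the ends of $I$. In particular $|\ell'|\le C\ell^{-1}$ and $|\ell''|\le C\ell^{-3}$. By (22),
$$K:=\frac{Q\ell-(a^2\ell')'}a=\theta-a^{-3n}\theta_{xx}=\theta+a^{-3n}\Big(\frac{2\chi}\theta+\frac{\chi_x^2}{4\theta^3}\Big).$$
Since $a,\theta\le1$ and $\theta+\chi\ge1$, and since $\chi_x\ne0$ at the ends of $I$,
$$K\ge1\qquad\text{and}\qquad K\ge c\,\ell^{-3} \tag{23}$$
for some $c=c(n,\eta)>0$.

### The metric

On $\mathbb R^{n-1}$, with radial coordinate $t$, take the cigar metric
$$g_F=dt^2+r(t)^2g_{S^{n-2}},\qquad r(t)=\zeta\tanh(t/\zeta).$$
It is smooth and has positive sectional curvature. Let $\tau$ be the smooth radial solution of $\Delta_F\tau=1$ with $\tau(0)=0$. Then
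$$\tau_t=r^{2-n}\int_0^tr^{n-2},\qquad t-C_n\zeta\le\tau_t\le t . \tag{24}$$

Define
$$M=\{(y,\xi)\in I\times\mathbb R^{n-1}:|\xi|\le\ell(y)\},$$
$$g=b^2dy^2+A^2g_F,\qquad A=\varepsilon a(y),\qquad b=1+\varepsilon^2\big(Q(y)-\zeta\big)\tau(t).$$
Because $\ell^2$ has simple zeros, $M$ is a smooth closed ball. For small $\varepsilon$, the metric $g$ is smooth on a neighbourhood of $M$. From now on, constants may depend on $n,\eta,\zeta$ but not on $\varepsilon$. The constant $C_\eta$ depends only on $n$ and $\eta$.

### Ricci curvature

The slices $\Sigma=\{y=\text{const}\}$ have unit normal $e=b^{-1}\partial_y$. They are umbilic, with principal curvature $k=a'/(ab)$. The variation formula for mean curvature gives
$$\begin{aligned}\mathrm{Ric}(e,e)&=-(n-1)\big(e(k)+k^2\big)-\frac{\Delta_\Sigma b}b\\&=-(n-1)\frac{a''}a-\frac{Q-\zeta}{a^2}+O(\varepsilon^2)=\frac\zeta{a^2}+O(\varepsilon^2).\end{aligned}$$

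Let $V$ be a unit vector tangent to $\Sigma$. The Codazzi equation gives
$$|\mathrm{Ric}(e,V)|=(n-2)|V(k)|=O(\varepsilon).$$
The quantities $k$, $e(k)$ and $\nabla_\Sigma^2b$ are bounded, so the Gauss and Riccati equations give
$$\mathrm{Ric}(V,V)=\mathrm{Ric}_\Sigma(V,V)+O(1)\ge c\,\varepsilon^{-2}.$$
Hence $\mathrm{Ric}>0$ on $M$ for small $\varepsilon$.

### Boundary curvature

Away from its two poles, $\partial M$ is the graph $t=\ell(y)$. Put $L=(b^2+A^2\ell'^2)^{1/2}$. The outward normal is
$$\nu=\frac b{AL}\,\partial_t-\frac{A\ell'}{bL}\,\partial_y .$$
By rotational symmetry, the principal directions are the meridian and the directions of $S^{n-2}$. In the spherical directions the principal curvature is
$$k_2=\nu\big(\log(Ar)\big)=\frac{b\,r_t}{ALr}-\frac{A'\ell'}{bL}\ge\frac{c/\varepsilon-C\varepsilon}{\ell L}.$$
Since $\ell L$ is bounded, $k_2\ge1$ for small $\varepsilon$.

The meridian curvature $k_1$ is the geodesic curvature of the graph in the metric $b^2dy^2+A^2dt^2$. The first variation of $\int L\,dy$ gives $bAk_1=bb_t/L-(A^2\ell'/L)'$. Expanding,
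$$bAL^3k_1=bb_t\big(b^2+2A^2\ell'^2\big)+A^2bb_y\ell'-b^2(A^2\ell')'-A^3A'\ell'^3 .$$
Using the bounds on $\ell'$ and $\ell''$, and then (23) and (24), we get
$$\frac{L^3k_1}\varepsilon=\frac{(Q-\zeta)\tau_t(\ell)-(a^2\ell')'}a+O(\varepsilon^2\ell^{-3})\ge\big(1-C_\eta\zeta-C\varepsilon^2\big)K .$$

Now $L^2\le1+C\varepsilon^2/\ell^2$. Where $\ell\ge\sqrt\varepsilon$, the first bound in (23) gives $KL^{-3}\ge1-C\varepsilon$. Where $\ell\le\sqrt\varepsilon$, the second gives
$$KL^{-3}\ge c\,(\ell^2+C\varepsilon^2)^{-3/2}\ge1$$
for small $\varepsilon$. The resulting bound extends to the poles by continuity. Thus, for $\zeta<1/C_\eta$,
$$\mathrm{II}\ge\kappa_\varepsilon,\qquad\text{where }\ \kappa_\varepsilon/\varepsilon\to1-C_\eta\zeta\ \text{ as }\varepsilon\to0 . \tag{25}$$

### The eigenvalue

The reflection $y\mapsto-y$ is an isometry and $u$ is odd, so $u$ has zero boundary mean. Using $r\le\zeta$, $\ell\le a^{n-1}$ and $L\ge b$ in its Rayleigh quotient, we obtain
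$$\limsup_{\varepsilon\to0}\frac{\sigma_1(M,g)}\varepsilon\le\frac{\int_Iu'^2a^{2n-2}\,dy}{\int_Iu^2a^{n-2}\tanh^{n-2}(\ell/\zeta)\,dy}.$$
Let $\zeta\to0$ and then $\eta\to0$. The right side tends to
$$\frac1{2(n-1)}\cdot\frac{\int_{-\pi/2}^{\pi/2}\cos^{3n/2}\vartheta\,d\vartheta}{\int_{-\pi/2}^{\pi/2}\sin^2\vartheta\,\cos^{3n/2-2}\vartheta\,d\vartheta}=\frac{3n/2-1}{2(n-1)}=c_n,$$
by one integration by parts.

By (25), the metric $\kappa_\varepsilon^2g$ has $\mathrm{Ric}>0$ and $\mathrm{II}\ge1$, and its first eigenvalue is $\sigma_1(M,g)/\kappa_\varepsilon$. For fixed $\eta$ and $\zeta$, its ratio of boundary area to volume is at least $c\,\varepsilon^{-2}$. A diagonal choice of parameters gives a sequence with $|\partial M|/|M|\to\infty$ and $\limsup\sigma_1\le c_n$. By Theorem 2, $\sigma_1\to c_n$. This proves Theorem 3. ∎

### Proof of Theorem 1

Theorem 3 gives $\beta_n\le c_n$, using metrics on the ball. Theorem 2 and (1) give $\liminf_{n\to\infty}\beta_n\ge3/4$. The uniform bound $\beta_n\ge\frac12+c$ was proved at the end of Section 5. ∎
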